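\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb,fullpage}
\usepackage{hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\hb}{\widehat{\beta}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\vol}{vol}
\renewcommand{\labelenumi}{(\roman{enumi})}

\swapnumbers
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{corollary}[subsection]{Corollary}
\newtheorem{lemma}[subsection]{Lemma}

\begin{document}

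\title{Outer actions of compact semisimple Lie groups are minimal}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In this article, we compute the relative commutant $N'\cap(N\rtimes G)$ for an
arbitrary action of a compact semisimple Lie group $G$ on an arbitrary factor $N$
with separable predual: it is generated by the elements of $G$ which act by inner
automorphisms. Hence every outer action of $G$ is minimal. For a general compact Lie
group, the only other obstruction to minimality comes from the central torus of the
identity component. We deduce the classification, up to conjugacy, of all actions of
connected compact semisimple Lie groups on the hyperfinite $\mathrm{II}_1$ factor. In
particular, a centre-free simple one has exactly one action on this factor which is
not inner. The proof is a study of the relative commutant as a braided-commutative
Yetter-Drinfel'd algebra.
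\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Actions of compact groups on factors}
The actions of a finite group on the hyperfinite $\mathrm{II}_1$ factor $R$ were
classified by A. Connes in the cyclic case (\cite{C2}) and by V. Jones in general
(\cite{J}); those of a compact abelian group were classified by V. Jones and
M. Takesaki (\cite{JT}). For a non-abelian connected compact group $G$, the work has
concentrated on two extreme classes of actions.

First, there are the \emph{minimal} actions, i.e.\ the faithful actions on a factor
$N$ such that $(N^G)'\cap N=\C$. They have a Galois theory (\cite{ILP}), and $G$ has
only one such action on $R$, up to conjugacy (S. Popa and A. Wassermann \cite{PW},
T. Masuda and R. Tomatsu \cite{MT}). See also \cite{Ni} for recent work on Rohlin
actions of compact groups.

Second, there are the \emph{ergodic} actions, for which $N^G=\C$ (\cite{HLS},
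\cite{W1}). A. Wassermann classified them for $\mathrm{SU}(2)$ (\cite{W2}), and
treated those of full multiplicity for $\mathrm{SU}(3)$ and
$\mathrm{SU}(2)\times\mathrm{SU}(2)$ (\cite{W3}); see (\cite{NeT}, section 1) for an
account.

A general action belongs to neither class, and, as far as we know, the classification
of all actions on $R$ was open for every non-abelian connected compact Lie group.

\subsection{Outer and strictly outer actions}
An action $\alpha$ of $G$ on a factor $N$ is \emph{outer} if $\alpha_g$ is not inner
for $g\neq e$, and \emph{strictly outer} if $N'\cap(N\rtimes G)=\C$. For a compact
group, strict outerness is the same as minimality. For a discrete group, it is the
same as outerness. In general it is stronger than outerness, as one sees already with
the circle (\ref{circle}), and the problem is to know when the two notions agree.

A. Marrakchi and S. Vaes proved that they agree when $N$ is a full factor
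(\cite{MV}). B. Morando proved that an action on a semi-finite factor is strictly
outer if no $\alpha_g$ with $g\neq e$ is approximately inner (\cite{Mo}). Both results
rest on a spectral gap, and they give nothing for $R$, whose automorphisms are all
approximately inner. We make no hypothesis on the factor, and obtain the following
(\ref{main}, \ref{cormain}).

\medskip\noindent\textbf{Theorem A.} {\it Let $\alpha$ be an action of a compact Lie
group $G$, with identity component $G^0$, on a factor $N$ with separable predual.
\begin{enumerate}
\item If $G^0$ is semisimple, then $N'\cap(N\rtimes G)$ is generated by the unitaries
$u^*\lambda_g$, where $g\in G$ and $u$ is a unitary of $N$ such that
$\alpha_g=\Ad u$. In particular, $\alpha$ is minimal if and only if it is outer.
\item In general, $\alpha$ is minimal if and only if it is outer and its restriction
to the identity component of the centre of $G^0$ is minimal.
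\end{enumerate}}
\medskip

With the uniqueness of minimal actions, this solves the classification problem for
connected semisimple groups (\ref{classification}). It is enough to state the result
for simply connected ones.

\medskip\noindent\textbf{Theorem B.} {\it Let $G$ be a simply connected compact Lie
group. The conjugacy classes of actions of $G$ on $R$ are in bijection with the pairs
$(K,[m])$, where $K$ is a closed normal subgroup of $G$, and $[m]$ is a probability
measure on the set $\Irr(K)$ of classes of irreducible representations of $K$, taken
modulo translation by the one-dimensional representations.}
\medskip

Here $K$ is the group of elements acting by inner automorphisms. For example, an
action of $\mathrm{PSU}(n)$ on $R$ is either inner or conjugate to the infinite tensor
power of the adjoint action on $M_n(\C)$.

\subsection{The relative commutant as a Yetter-Drinfel'd algebra}
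Our starting point is the work \cite{ET} of M. Enock and T. Timmermann. They show that
a braided-commutative Yetter-Drinfel'd algebra, which carries an action of a quantum
group and an action of its dual, is the basis of a quantum transformation groupoid,
and that, under a condition on a weight, exchanging the two actions gives the dual
groupoid (\cite{ET}, 6.5). They also observe that the relative commutant
$B=N'\cap(N\rtimes G)$ is such an algebra (\cite{ET}, 7.3.1). They do not ask which
algebras $B$ can occur. We answer this question, and we use their structure three
times.

First, the action of $\widehat G$ on $B$ is ergodic, and its spectrum is a closed
normal subgroup, to which we can restrict. Braided-commutativity then forces the
action of $G$ to fix exactly the centre of $B$, so that $B$ is a direct integral of
factors, each with an ergodic action of $G$. We call them the fibres of $B$.

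Second, each fibre has a Yetter-Drinfel'd algebra of its own, whose character is
symmetric under the exchange of the two actions. This is a numerical counterpart of
the duality of \cite{ET}, which we prove directly. It gives a doubling inequality,
from which we deduce that, for $G$ semisimple, the fibres are matrix algebras. This
step is the special case $N^G=\C$ of Theorem A(i), which was asked about in \cite{HLS}
and proved for $\mathrm{SU}(2)$ in \cite{W2}.

Third, the action of $G$ on $B$ being now inner, braided-commutativity shows that the
implementing unitaries are eigenvectors for $\widehat G$. This means that the action
on $N$ is inner.

Some other ideas are borrowed. The equivariant modules of an ergodic action come from
\cite{W1} and \cite{DY}, and the description of a Yetter-Drinfel'd algebra by natural
transformations is close to \cite{NY}. The algebra of \ref{rep} is a version of the
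full centre of \cite{D}, and \ref{reciprocity} is analogous to the modular invariance
proved in \cite{BEK}. Lemma \ref{wiener} is a form of Wiener's inequality for positive
definite functions (see \cite{S}). Lemma \ref{finite} and Proposition \ref{noinner}
were suggested by the theorem of Calabi and Yau on infinite volume and by Bieberbach's
theorem on crystallographic groups.

\medskip
Here is the plan.

In chapter \ref{pre}, we fix the notations and state the known results that we use.

In chapter \ref{spec}, we study the spectrum and the centre of a braided-commutative
Yetter-Drinfel'd algebra whose dual action is ergodic.

In chapter \ref{dual}, we construct the Yetter-Drinfel'd algebra of a fibre, and prove
the symmetry and the doubling inequality.

In chapter \ref{fibres}, we determine the fibres.

In chapter \ref{relcom}, we prove Theorem A, and, in chapter \ref{class}, Theorem B.

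Chapter \ref{ex} contains examples.

\section{Preliminaries}\label{pre}

\subsection{Compact Lie groups}\label{groups}
All groups are compact Lie groups, with their Haar probability measure.
Representations are unitary and strongly continuous. If $V$ is a finite-dimensional
representation with an orthonormal basis $(e_k)$, we write $V_{kl}(g)=(V(g)e_l|e_k)$
for its coefficients and $\chi_V$ for its character. The coefficients span a
$*$-algebra $\cO(G)$. We denote by $\lambda$ and $\rho$ the left and right regular
representations, and by $\cL(G)$ the von Neumann algebra generated by $\lambda$.

Simply connected groups are supposed connected. Such a group is a product of simple
groups and is perfect. Every connected group has a finite covering $T\times S$, with
$T$ a torus and $S$ simply connected. The trivial group is counted as semisimple.

\subsection{Actions and crossed products}\label{cross}
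Actions on von Neumann algebras are pointwise $\sigma$-weakly continuous, $\otimes$ is
the von Neumann tensor product, and $Z(\cdot)$ denotes the centre. An element is
\emph{$G$-finite} if its orbit spans a finite-dimensional space.

Let $\alpha$ be an action of $G$ on $N$. The crossed product $N\rtimes G$ is generated
by $N$ and by unitaries, again denoted $\lambda_g$, which implement $\alpha$. For
$a\in N$, let $\tilde a\in N\otimes L^\infty(G)$ be the function
$g\mapsto\alpha_g(a)$. Then $a\mapsto\tilde a$, $\lambda_g\mapsto1\otimes\rho_g$ is an
isomorphism of $N\rtimes G$ onto the fixed point algebra of $N\otimes B(L^2(G))$ under
$\alpha\otimes\Ad\lambda$ (\cite{NaT}).

An action on a factor is strictly outer if and only if it is minimal (\cite{V}, 6.2).
An automorphism of a factor which fixes a non-zero projection $p$ is inner if and only
if its restriction to the corner defined by $p$ is inner (\cite{C1}, 1.5.2).

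\subsection{Coactions and their spectra}\label{coactions}
A \emph{coaction} of $G$, or action of $\widehat G$, on a von Neumann algebra $B$ is
an injective normal unital $*$-homomorphism $\hb:B\to B\otimes\cL(G)$ which is
co-associative for the coproduct $\lambda_g\mapsto\lambda_g\otimes\lambda_g$. It is
\emph{ergodic} if $\hb(b)=b\otimes1$ only for $b\in\C$.

The predual of $\cL(G)$ is the Fourier algebra $A(G)$, a regular Banach algebra of
functions on $G$ containing $C^\infty(G)$. The formula $\pi(f)=(\id\otimes f)\hb$
defines a contractive unital representation of $A(G)$ on $B$. We have
$\hb\circ\pi(f)=(\id\otimes\Psi_f)\circ\hb$, where $\Psi_f$ is the normal map of
$\cL(G)$ such that $\Psi_f(\lambda_g)=f(g)\lambda_g$.

The \emph{spectrum} $\Sp(b)$ of $b\in B$ is the set of common zeros of the $f$ such
that $\pi(f)b=0$, and $\Sp(\hb)$ is the set of common zeros of the $f$ such that
$\pi(f)=0$. We use the following standard facts (\cite{NaT}, chap.\ IV). The set
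$\Sp(b)$ is empty only if $b=0$. If $f$ vanishes near $\Sp(b)$, then $\pi(f)b=0$.
Moreover,
\[\Sp(\pi(f)b)\subset\Sp(b)\cap\operatorname{supp}f,\qquad \Sp(b^*)=\Sp(b)^{-1},\qquad
\Sp(bb')\subset\Sp(b)\Sp(b').\]
For $O\subset G$ open, let $B(O)=\{b\in B:\Sp(b)\subset O\}$. This space is stable
under all $\pi(f)$, and is non-zero if and only if $O$ meets $\Sp(\hb)$.

The \emph{dual coaction} on $N\rtimes G$ is given by $\widehat\alpha(a)=a\otimes1$ and
$\widehat\alpha(\lambda_g)=\lambda_g\otimes\lambda_g$. Its fixed point algebra is $N$.
More generally, if $H$ is a closed subgroup, the elements with spectrum in $H$ are
exactly those of $N\rtimes H$ (\cite{NaT}, chap.\ VII; \cite{BB}, section 3).

\subsection{Braided-commutative Yetter-Drinfel'd algebras}\label{YD}
A \emph{Yetter-Drinfel'd algebra} over $G$ is a von Neumann algebra $B$ with an action
$\beta$ and a coaction $\hb$ such that
\[\hb\circ\beta_g=(\beta_g\otimes\Ad\lambda_g)\circ\hb\quad\text{for all }g\in G.\]
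It is \emph{braided-commutative} if $\hb(B)$ commutes, for every $a\in B$, with the
function $\tilde a:g\mapsto\beta_g(a)$. Up to left and right conventions, these are
the definitions of (\cite{ET}, 2.4 and 2.5) in the case of a group.

The main example is that of (\cite{ET}, 7.3.1). Let $\alpha$ be an action of $G$ on a
factor $N$, let $B=N'\cap(N\rtimes G)$, and let $\beta_g$ and $\hb$ be the
restrictions to $B$ of $\Ad\lambda_g$ and $\widehat\alpha$. For $a\in B$, the element
$\tilde a$ commutes with $N\otimes1$ and with all $\lambda_g\otimes\lambda_g$, hence
with $\widehat\alpha(N\rtimes G)$. So $B$ is a braided-commutative Yetter-Drinfel'd
algebra. Its coaction is ergodic because $B\cap N=\C$. We shall write
$K(\alpha)=\Sp(\hb)$.

\subsection{Ergodic and minimal actions}\label{known}
If $G$ acts ergodically on a von Neumann algebra $M$, the invariant normal state
$\tau$ is a faithful trace, and every irreducible representation $V$ has multiplicity
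at most $\dim V$ in $M$ (\cite{HLS}).

Every compact Lie group has a minimal action on $R$ (\cite{W3}), and any two such
actions are conjugate (\cite{MT}).

\section{Yetter-Drinfel'd algebras with an ergodic coaction}\label{spec}

In this chapter, $(B,\beta,\hb)$ is a braided-commutative Yetter-Drinfel'd algebra
over $G$, and $\hb$ is ergodic. We show that $\Sp(\hb)$ is a closed normal subgroup
(\ref{subgroup}), that the maps $\pi(f)$ are independent over the centre of $B$
(\ref{indep}), and we compute this centre when $\Sp(\hb)=G$ (\ref{centre}).

\begin{lemma}\label{support}
Let $O$ be an open set which meets $\Sp(\hb)$. If $c\in B$ satisfies $cB(O)=0$, then
$c=0$.
\end{lemma}
\begin{proof}
Let $p\neq0$ be the supremum of the left supports of the elements of $B(O)$. We must
show that $p=1$. For $b\in B(O)$, all slices $\pi(f)b$ of $\hb(b)$ belong to $pB$.
Therefore $\hb(p)\leq p\otimes1$, and $(1-p)\pi(f)(p)=0$ for all $f$.

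As $\hb$ is multiplicative, we have
$\pi(V_{kl})(ab)=\sum_m\pi(V_{km})(a)\,\pi(V_{ml})(b)$. Using
$\sum_lV_{ml}\overline{V_{nl}}=\delta_{mn}$, we get, for all $a,b\in B$,
\[\pi(V_{kn})(a)\,b=\sum_l\pi(V_{kl})\bigl(a\,\pi(\overline{V_{nl}})(b)\bigr).\]
For $a=1-p$ and $b=p$, the right-hand side vanishes. Hence $\hb(1-p)(p\otimes1)=0$. So
$\hb(p)=p\otimes1$, and $p=1$ by ergodicity.
\end{proof}

\begin{proposition}\label{subgroup}
The set $\Sp(\hb)$ is a closed normal subgroup of $G$.
\end{proposition}
\begin{proof}
It is closed, contains $e$, and is stable under inversion. Let $O$ and $O'$ be open
neighbourhoods of two of its points $g$ and $g'$. By \ref{support}, $B(O)B(O')\neq0$,
so $OO'$ meets $\Sp(\hb)$; hence $gg'\in\Sp(\hb)$. Finally, the Yetter-Drinfel'd
condition gives $\beta_h\pi(f)\beta_h^{-1}=\pi(f(h^{-1}\cdot h))$, which proves
normality.
\end{proof}

\begin{proposition}\label{indep}
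Let $f_1,\dots,f_n\in A(G)$ and $z_1,\dots,z_n\in Z(B)$ be such that
$\sum_lz_l\,\pi(f_l)b=0$ for all $b\in B$. Then $\sum_lf_l(g)z_l=0$ for all
$g\in\Sp(\hb)$.
\end{proposition}
\begin{proof}
Suppose that this fails at $g\in\Sp(\hb)$. There is then a point $(\zeta_l)$ in the
joint spectrum of $(z_l)$ such that $F=\sum_l\zeta_lf_l$ does not vanish at $g$. By
regularity of $A(G)$, there is $F'\in A(G)$ such that $FF'=1$ on an open neighbourhood
$O$ of $g$. Choose $\varepsilon>0$ with $\varepsilon\sum_l\|f_lF'\|_{A(G)}<1$, and a
non-zero central projection $c$ with $\|c(z_l-\zeta_l)\|\leq\varepsilon$ for all $l$.

For $b\in B(O)$, we have $b=\pi(F)\pi(F')b$. The hypothesis, applied to $\pi(F')b$,
gives
\[cb=\sum_l(\zeta_l-z_l)\,c\,\pi(f_lF')b.\]
Each $\pi(f_lF')b$ belongs to $B(O)$. So the number
$s=\sup\{\|cb\|:b\in B(O),\ \|b\|\leq1\}$ satisfies
$s\leq\varepsilon s\sum_l\|f_lF'\|_{A(G)}$. Thus $s=0$, which contradicts
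\ref{support}.
\end{proof}

\begin{theorem}\label{centre}
Suppose that $\Sp(\hb)=G$. Then:
\begin{enumerate}
\item $Z(B)=B^G$.
\item If $B$ has separable predual, then $(B,\beta)$ is a direct integral
$\int^\oplus(B_x,\beta^x)\,d\mu(x)$ of ergodic actions of $G$ on factors.
\end{enumerate}
\end{theorem}
\begin{proof}
(i) If $a\in B^G$, then $\tilde a=a\otimes1$ commutes with $\hb(b)$. Slicing with the
constant function $1$, we get $ab=ba$.

Conversely, let $z\in Z(B)$ be $G$-finite, and write $\tilde z=\sum_lz_l\otimes\phi_l$
with $z_l\in Z(B)$ and $\phi_l\in\cO(G)$, acting by multiplication on $L^2(G)$. Given
$\xi,\eta\in L^2(G)$, put $f_l(g)=([\lambda_g,\phi_l]\xi|\eta)$. Slicing the relation
$[\hb(b),\tilde z]=0$, we get $\sum_lz_l\,\pi(f_l)b=0$. By \ref{indep}, $\tilde z$
commutes with $1\otimes\lambda_g$ for all $g$. So $\tilde z$ is constant and
$z\in B^G$. The $G$-finite elements are $\sigma$-weakly dense in $Z(B)$, which gives
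(i).

(ii) Choose a faithful normal invariant state $\omega$, and a separable unital
invariant $\sigma$-weakly dense $C^*$-subalgebra $\mathfrak C$ on which $G$ acts
norm-continuously. By (i), $E=\int\beta_g\,dg$ is the $\omega$-preserving conditional
expectation onto $Z(B)$. The central decomposition
$\omega|_{\mathfrak C}=\int\omega_x\,d\mu(x)$ is therefore given by
$\omega_x(c)=E(c)(x)$, and $B=\int^\oplus B_x\,d\mu(x)$, where $B_x$ is the factor
generated by $\mathfrak C$ in the GNS representation of $\omega_x$ (\cite{T}, IV.6 and
IV.8). Using countable dense subsets of $\mathfrak C$ and $G$, we may discard a null
set so that each $\omega_x$ is invariant, and each $E(c)$, for $c\in\mathfrak C$, acts
as a scalar in $B_x$. Then $G$ acts on $B_x$. The average over $G$ is a normal map of
$B_x$ sending the image of $\mathfrak C$ to $\C$, so this action is ergodic.
\end{proof}

\section{Duality for a fibre}\label{dual}

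In this chapter, $\alpha$ is an ergodic action of a connected group $G$ on a factor
$M$. We construct a Hilbert space which carries the two actions of the associated
Yetter-Drinfel'd algebra (\ref{rep}), we prove that its character is symmetric in
these two actions (\ref{reciprocity}), and we deduce a doubling inequality
(\ref{doubling}).

\subsection{Equivariant modules}\label{modules}
For finite-dimensional representations $V$ and $W$, we denote again by $\alpha$ the
diagonal action on $B(V,W)\otimes M$. A \emph{module} is a pair $X=(V,p)$, where $p$
is an invariant projection of $B(V)\otimes M$. If $Y=(W,q)$ is another one, let
$\cA(X,Y)$ be the space of $G$-finite elements of $q(B(V,W)\otimes M)p$. Its invariant
elements are the \emph{morphisms} from $X$ to $Y$. We put $\tr=\Tr\otimes\tau$ and
equip $\cA(X,Y)$ with the scalar product $\tr(y^*x)$. We write $W\otimes X$ for the
module $(W\otimes V,1\otimes p)$.

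By \ref{known}, the isotypic components of $\cA(X,Y)$ are finite-dimensional, so they
do not change under completion. Each module is a finite direct sum of irreducible
ones. Let $(X_i)_{i\in I}$ be representatives of the irreducible modules, with
$X_0=(\C,1)$. We write $\cA_{ij}=\cA(X_j,X_i)$ and $\cA=\cA_{00}$, we denote by $1_i$
the unit of $\cA_{ii}$, and we put $d_i=\tr(1_i)$.

A morphism $t:X_j\to V\otimes X_i$ has the form $\sum_ke_k\otimes t_k$, where the
$t_k\in\cA_{ij}$ satisfy
\begin{equation}\label{eq:comp}
\alpha_g^{-1}(t_k)=\sum_lV_{kl}(g)\,t_l.
\end{equation}
So, for $V$ irreducible, the multiplicity of $X_j$ in $V\otimes X_i$ is the
multiplicity of $\overline V$ in $\cA_{ij}$. If $t$ is an isometry, then
\begin{equation}\label{eq:iso}
\sum_kt_k^*t_k=1_j,\qquad\sum_kt_kt_k^*=\frac{d_j}{d_i}\,1_i,
\end{equation}
because the second sum is invariant and has trace $d_j$.

Let $\cK$ be the completion of the algebraic direct sum $\bigoplus_i\cA_{ii}$ for the
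scalar product $(b|c)=\sum_id_i\tr(c_i^*b_i)$, and $Q_i$ the projection on the closure
of $\cA_{ii}$. We denote by $U$ the representation of $G$ on $\cK$, or on any
$\cA_{ij}$, and we put $U(f)=\int f(g)U_g\,dg$.

\begin{proposition}\label{rep}
There is a unital $*$-representation $\pi$ of $C(G)$ on $\cK$ such that:
\begin{enumerate}
\item $U_h\pi(f)U_h^*=\pi(f(h^{-1}\cdot h))$ for all $h\in G$;
\item if $x\in\cA_{ij}$ and $\alpha_g^{-1}(x)=\sum_lf_l(g)x_l$, with $f_l\in\cO(G)$
and $x_l\in\cA_{ij}$, then $x\,b_j=\sum_l(\pi(f_l)b)_i\,x_l$ for all $b\in\cK$;
\item for $f\in\cO(G)$, $b\in\cA_{jj}$ and $c\in\cA_{ii}$, the number $(\pi(f)b|c)$ is
$d_id_j$ times the trace of the finite rank operator $y\mapsto c^*\,U(f)(y)\,b$ on
$\cA_{ij}$.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $b\in\bigoplus_i\cA_{ii}$. Decomposing modules into irreducible ones, we extend
$b$ uniquely to a family $b_X\in\cA(X,X)$ such that $b_{X_i}=b_i$ and $t\,b_X=b_Y\,t$
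for every morphism $t:X\to Y$. We view $b_{V\otimes X}$ as a matrix with entries in
$\cA(X,X)$. The family $X\mapsto(b_{V\otimes X})_{kl}$ again commutes with morphisms,
so we may define
\[(\pi(V_{kl})b)_X=(b_{V\otimes X})_{kl}.\]
As $b_{V\otimes X}$ is natural in $V$, this defines $\pi(f)b$ linearly in
$f\in\cO(G)$. If $b\in\cA_{jj}$, then $(\pi(V_{kl})b)_i$ vanishes unless $X_j$ occurs
in $V\otimes X_i$, that is, unless $X_i$ occurs in $\overline V\otimes X_j$. So
$\pi(f)$ preserves the algebraic direct sum. The entries of $b_{V\otimes W\otimes X}$
show that $\pi$ is multiplicative, and $\pi(1)=\id$.

The relation $(U_hb)_X=\alpha_h(b_X)$ gives (i). For a morphism
$t:X_j\to V\otimes X_i$, the relation $t\,b_j=b_{V\otimes X_i}\,t$ reads
$t_kb_j=\sum_l(\pi(V_{kl})b)_i\,t_l$. By \eqref{eq:comp}, this is (ii) for $x=t_k$,
and such elements span $\cA_{ij}$.

To prove (iii), let $V$ be irreducible, and let $t$ run over a maximal family of
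isometric morphisms $X_j\to V\otimes X_i$ with orthogonal ranges. Then
\[(\pi(V_{kl})b|c)=d_i\sum_t\tr(c^*\,t_k\,b\,t_l^*).\]
By Schur's relations, the $t_k$ form an orthogonal basis of the
$\overline V$-isotypic component of $\cA_{ij}$, with $\tr(t_k^*t_k)=d_j/\dim V$. The
operator $U(V_{kl})$ sends each $t_l$ to $t_k/\dim V$, and annihilates the other basis
vectors and the other components. So the trace in (iii) is
$d_j^{-1}\sum_t\tr(t_l^*c^*t_kb)$, as required.

The antilinear bijection $y\mapsto y^*$ from $\cA_{ij}$ to $\cA_{ji}$ transforms the
operator of (iii) into $y\mapsto b^*\,U(\bar f)(y)\,c$. Hence
$(\pi(f)b|c)=(b|\pi(\bar f)c)$. It follows that $\sum_k\pi(V_{kl})^*\pi(V_{kl})=1$, so
all $\pi(f)$ are bounded. Since the $*$-characters of $\cO(G)$ are the points of $G$,
$\pi$ extends to $C(G)$. Then (i) and (ii) extend by continuity.
\end{proof}

We extend $\pi$ to bounded Borel functions. A class function $f\in\cO(G)$ will be
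written $f=\sum_V\hat f(V)\dim(V)\chi_V$; then $U(f)$ acts by $\hat f(V)$ on the
$\overline V$-isotypic component. For two class functions $f,\phi\in\cO(G)$, we put
\[\cZ_i(f,\phi)=\Tr\bigl(Q_i\,U(\phi)\,\pi(f)\bigr).\]
This makes sense because $Q_iU(\phi)$ has finite rank. As $Q_i$ commutes with
$U(\phi)$, we have $\cZ_i(f,\phi)\geq0$ if $f\geq0$ and $\hat\phi\geq0$.

\begin{theorem}\label{reciprocity}
If $\hat f$ and $\hat\phi$ are real, then $\cZ_i(\phi,f)=\overline{\cZ_i(f,\phi)}$.
\end{theorem}
\begin{proof}
Let $x$ and $y$ run over a basis of $\cA_{ii}$ which is orthonormal for $\tr$ and made
of isotypic vectors, and write $U(f)x=f_x\,x$ and $U(\phi)y=\phi_y\,y$. By
\ref{rep}(iii),
\[\cZ_i(f,\phi)=d_i^{-1}\sum_y\phi_y\,(\pi(f)y|y)=d_i\sum_{x,y}f_x\,\phi_y\,\tr(x^*y^*xy).\]
The sum is finite, and $\tr(y^*x^*yx)$ is the complex conjugate of $\tr(x^*y^*xy)$.
\end{proof}

\subsection{Dirichlet and Fej\'er kernels}\label{kernels}
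We fix a bi-invariant Riemannian metric on $G$. Let $|g|$ be the distance from $g$ to
$e$, let $O_r=\{g:|g|\leq r\}$, and let $\kappa=\dim G$. The symbols $\lesssim$ and
$\asymp$ involve constants which depend only on $G$ and the metric. For $0<r\leq1$, we
have $\vol(O_r)\asymp r^\kappa$.

Let $\ell(V)$ be the largest norm of a weight of $V$. We scale the metric so that
$\ell(V)>1$ for every non-trivial irreducible $V$. We have
$\ell(\overline V)=\ell(V)$ and $\ell(V\otimes W)\leq\ell(V)+\ell(W)$. Writing $g$ as
the exponential of a vector of norm $|g|$, we also get
\begin{equation}\label{eq:cos}
\operatorname{Re}\chi_V(g)\geq\tfrac12\dim V\quad\text{if }\ell(V)\,|g|\leq1.
\end{equation}
For $L\geq0$, let
\[D_L=\sum_{\ell(V)\leq L}\dim(V)\chi_V,\qquad F_L=D_{L/2}^2/D_{L/2}(e),\qquad P_L=U(D_L),\]
where $V$ runs over $\Irr(G)$. Then $P_L$ is the projection on the sum of the isotypic
components with $\ell(V)\leq L$. Weyl's dimension formula gives
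$D_L(e)\asymp(1+L)^\kappa$.

The function $F_L$ is positive with integral $1$, and is a positive combination of
characters. So $0\leq\hat F_L\leq1$, and $\hat F_L(V)=0$ if $\ell(V)>L$. If
$\ell(V)\leq L/4$, then
\[\int D_{L/2}^2\,\overline{\chi_V}\ \geq\int D_{L/2}\,D_{L/4}\,\overline{\chi_V}
=D_{L/4}(e)\dim V,\]
so that $\hat F_L(V)\gtrsim1$. Therefore
\begin{equation}\label{eq:fejer}
U(F_L)\leq P_L\lesssim U(F_{4L}).
\end{equation}
By \eqref{eq:cos}, we have $F_L\gtrsim L^\kappa$ on $O_{1/L}$ for $L\geq1$.

\begin{lemma}\label{wiener}
Let $\nu$ be a finite positive measure on $G$, invariant under conjugation, such that
$\nu(\chi_V)\geq0$ for all $V$. Then:
\begin{enumerate}
\item $\nu(O_{2r})\lesssim\nu(O_r)$ for all $r>0$;
\item $\nu(F_L)\asymp L^\kappa\,\nu(O_{1/L})$ for all $L\geq1$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $k_r=1_{O_r}/\vol(O_r)$ and $\psi_r=k_r*k_r$. The class function $\psi_r$ has an
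absolutely convergent Fourier series, with coefficients $\hat k_r(V)^2\geq0$. It
vanishes outside $O_{2r}$, is at most $1/\vol(O_r)$, and is at least
$\vol(O_{r/2})/\vol(O_r)^2$ on $O_{r/2}$.

(i) By invariance of $\nu$, we have, for all $g\in G$,
\[\nu(\psi_r(g^{-1}\cdot))=\sum_V\hat k_r(V)^2\,\chi_V(g^{-1})\,\nu(\chi_V)\leq\nu(\psi_r).\]
Hence $\nu(gO_{r/2})\lesssim\nu(O_{2r})$. As $O_{4r}$ is covered by a bounded number
of translates of $O_{r/2}$, we get $\nu(O_{4r})\lesssim\nu(O_{2r})$.

(ii) The lower bound follows from the pointwise bound on $F_L$. By \eqref{eq:cos}, we
have $\hat F_L\leq4\hat\psi_{1/L}$. So
$\nu(F_L)\leq4\nu(\psi_{1/L})\lesssim L^\kappa\nu(O_{2/L})$, and we conclude by (i).
\end{proof}

\begin{theorem}\label{doubling}
Let $n_i(r,L)=\Tr\bigl(Q_iP_L\,\pi(1_{O_r})\bigr)$. Then, for all $i\in I$, $r>0$ and
$L\geq1$,
\[n_i(2r,2L)\lesssim n_i(r,L).\]
\end{theorem}
\begin{proof}
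The formula $\nu_L(f)=\Tr(Q_iU(F_L)\pi(f))$ defines a positive measure on $G$, which
is invariant under conjugation by \ref{rep}(i). By \ref{reciprocity},
$\nu_L(\chi_V)=\overline{\cZ_i(F_L,\chi_V)}\geq0$. So \ref{wiener} applies to $\nu_L$.

By \ref{reciprocity} again, $\nu_L(F_{1/r})=\nu_{1/r}(F_L)$. For $r\leq1$ and
$L\geq1$, \ref{wiener}(ii) turns this into
\[\nu_L(O_r)\asymp(rL)^\kappa\,\nu_{1/r}(O_{1/L}).\]
Since $O_{1/(8L)}\subset O_{1/L}$, we get $\nu_{8L}(O_r)\lesssim\nu_L(O_r)$ for
$r\leq1$. This remains true for $r>1$, because $\nu_{8L}(G)\lesssim\nu_{8L}(O_1)$ by
\ref{wiener}(i). Using \eqref{eq:fejer} and \ref{wiener}(i), we conclude that
\[n_i(2r,2L)\lesssim\nu_{8L}(O_{2r})\lesssim\nu_{8L}(O_r)\lesssim\nu_L(O_r)\leq n_i(r,L).\qedhere\]
\end{proof}

\section{Structure of the fibres}\label{fibres}

We keep the notations of chapter \ref{dual}. For $\xi$ in the Lie algebra
$\mathfrak g$ of $G$, let $\delta_\xi$ be the corresponding derivation of $\cA$, and
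let $\mathfrak n$ be the set of $\xi$ such that $\delta_\xi=[h,\cdot\,]$ for some
$h\in\cA$. When $\mathfrak n=0$, we show that $I$ is finite (\ref{atom},
\ref{finite}), and then, for $G$ semisimple, that $M$ is finite-dimensional
(\ref{noinner}). The general result is \ref{thfibre}.

\begin{lemma}\label{atom}
Suppose that $\mathfrak n=0$. Then $\sum_id_i^2<\infty$, and the projection
$\pi(1_{\{e\}})$ has rank one.
\end{lemma}
\begin{proof}
Let $b$ be in the range of $\pi(1_{\{e\}})$. By \ref{rep}(ii), $xb_j=b_ix$ for all
$x\in\cA_{ij}$. As $M$ is a factor, $b_0$ is a scalar $c$, and \eqref{eq:iso} then
gives $b_j=c1_j$ for all $j$. So $\|b\|^2=|c|^2\sum_jd_j^2$. It is therefore enough to
prove that the probability measure $\mu(f)=(\pi(f)1_0|1_0)$ has an atom at $e$.

For a bounded Borel function $f$, let $h(f)=(\pi(f)1_0)_0\in L^2(M)$. We have
$n_0(r,1)=\mu(O_r)$. By \ref{doubling}, this number is strictly positive, and, for
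each $L$, the ratio $n_0(r,L)/\mu(O_r)$ is bounded in $r$. So, for each $y\in\cA$,
there is a constant $C_y$ such that $\|\pi(1_{O_r})y\|^2\leq C_y^2\,\mu(O_r)$. If $f$
vanishes outside $O_r$, the Cauchy-Schwarz inequality gives
\begin{equation}\label{eq:cs}
|(h(f)|y)|\leq C_y\,\|f\|_\infty\,\mu(O_r).
\end{equation}

Let $(\xi_s)$ be an orthonormal basis of $\mathfrak g$, and $(x_s)$ the corresponding
exponential coordinates near $e$. For small $r$ and a homogeneous polynomial $q$ in
these coordinates, put $h_r(q)=h(1_{O_r}q)/\mu(O_r)$. By \ref{rep}(i), the map $h_r$
is equivariant. So the $h_r(q)$ with $\deg q\leq2$ belong to a finite-dimensional
subspace $E$ of $\cA$ which contains $1$ and does not depend on $r$.

Let $a\in\cA$, and write $\alpha_g^{-1}(a)=\sum_lf_l(g)a_l$. By \ref{rep}(ii), we have
$a\,h(f)=\sum_lh(f_lf)\,a_l$. We expand each $f_l$ to the first order at $e$, and
bound the remainder by \eqref{eq:cs}. We get, as $r\to0$,
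\begin{equation}\label{eq:taylor}
[a,h_r(q)]=-\sum_sh_r(x_sq)\,\delta_{\xi_s}(a)+O(r^{\deg q+2}),
\end{equation}
in the sense that the estimate holds after taking the scalar product with any fixed
$y\in\cA$.

For $q=x_sx_t$, \eqref{eq:taylor} and \eqref{eq:cs} give
$([a,h_r(q)]|y)=O(r^3)$. As $M$ is a factor, finitely many of the linear forms
$w\mapsto([a,w]|y)$ separate the points of $E/\C1$. Therefore, in $E$,
\[h_r(x_sx_t)=\Sigma_{st}(r)\,1+O(r^3),\qquad\text{where}\quad
\Sigma_{st}(r)=\frac1{\mu(O_r)}\int_{O_r}x_sx_t\,d\mu.\]
Applying now \eqref{eq:taylor} to $q=x_t$, we obtain
\begin{equation}\label{eq:inner}
[h_r(x_t),a]=\sum_s\Sigma_{st}(r)\,\delta_{\xi_s}(a)+O(r^3).
\end{equation}

Suppose that $\mu(\{e\})=0$. The inequality $\mu(O_{r/2})\geq(1-r^{1/2})\mu(O_r)$
cannot hold for all small $r$, since $\prod_n(1-(2^{-n}r)^{1/2})>0$. So it fails along
a sequence $r_n\to0$, and then $\Tr\Sigma(r_n)\geq r_n^{5/2}/4$. We may assume that
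the positive matrices $\Sigma(r_n)/\Tr\Sigma(r_n)$ converge to a matrix $\Sigma$ of
trace $1$. Choose $t$ such that $\xi=\sum_s\Sigma_{st}\xi_s$ is non-zero. Dividing
\eqref{eq:inner} by $\Tr\Sigma(r_n)$, we see that $\delta_\xi$ is a pointwise weak
limit of derivations $[w,\cdot\,]$ with $w\in E$. These form a finite-dimensional,
hence closed, space. So $\xi\in\mathfrak n$, a contradiction.
\end{proof}

\begin{lemma}\label{finite}
If $\sum_id_i^2<\infty$, then $I$ is finite.
\end{lemma}
\begin{proof}
Let $\varrho(i,j)$ be the least value of $\ell(V)$ such that $X_j$ occurs in
$V\otimes X_i$. By \ref{modules}, $\varrho$ is a distance on $I$, with finite balls.
Let $\cA_{ji}(L)=P_L\cA_{ji}$. Computing the trace of the unit of $V\otimes X_j$,
multiplying by $\dim V$ and summing over $\ell(V)\leq L$, we get
\begin{equation}\label{eq:count}
d_j\,D_L(e)=\sum_{i:\,\varrho(i,j)\leq L}d_i\,\dim\cA_{ji}(L).
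\end{equation}

Choose isometric morphisms $s:X_j\to V\otimes X_0$ and $t:X_i\to W\otimes X_0$ with
$\ell(V)=\varrho(0,j)$ and $\ell(W)=\varrho(0,i)$. The operators
$Y_{kl}:y\mapsto s_k\,y\,t_l^*$ from $\cA_{ji}$ to $\cA$ send $\cA_{ji}(L)$ into
$P_{L'}\cA$, where $L'=L+\varrho(0,i)+\varrho(0,j)$. By \eqref{eq:iso}, they satisfy
$\sum Y_{kl}^*Y_{kl}=1$ and $\sum Y_{kl}Y_{kl}^*=d_id_j$. Using \ref{known}, we get
\[\dim\cA_{ji}(L)=\sum_{k,l}\Tr(Y_{kl}P_LY_{kl}^*)\leq d_id_j\dim P_{L'}\cA\leq d_id_j\,D_{L'}(e).\]

Take $L=\varrho(0,j)/2$ in \eqref{eq:count}. The indices $i$ of the sum satisfy
$L\leq\varrho(0,i)\leq3L$, so $L'\leq6L$. Therefore
\[\sum_{i:\,\varrho(0,i)\geq L}d_i^2\ \geq\ D_L(e)/D_{6L}(e)\ \gtrsim\ 1.\]
If $I$ were infinite, $L$ could be taken arbitrarily large, and the series
$\sum_id_i^2$ would diverge.
\end{proof}

\begin{proposition}\label{noinner}
If $G$ is semisimple and $\mathfrak n=0$, then $M$ is finite-dimensional.
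\end{proposition}
\begin{proof}
By \ref{atom} and \ref{finite}, $I$ is finite, so each $P_L\cK$ is finite-dimensional.
The operator $\Lambda=\pi(|\cdot|)$ commutes with $U$, and its kernel is the line
spanned by the invariant vector $\sum_i1_i$. The integer $n(r,L)=\sum_in_i(r,L)$ is
the number of eigenvalues of $\Lambda$ on $P_L\cK$ which are at most $r$, counted with
multiplicity. By \ref{doubling}, there is an integer $C$ such that
$n(2r,2L)\leq C\,n(r,L)$ for $r>0$ and $L\geq1$.

Suppose that $M$ is infinite-dimensional, so that $\dim P_L\cK\to\infty$. For large
$L$, let $r_L$ be the smallest non-zero eigenvalue of $\Lambda$ on $P_L\cK$. It is a
non-increasing function of $L$. We have $n(r_L/2,L)=1$, and therefore
\begin{equation}\label{eq:few}
n(r_L,2L)\leq C.
\end{equation}
If $r_L$ were bounded below, a fixed number of applications of the doubling inequality
would bound $\dim P_L\cK=n(\operatorname{diam}G,L)$. So $r_L\to0$.

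Let $W$ be a faithful self-conjugate representation of $G$ containing the trivial one,
and $\mathcal F$ the span of its coefficients. Take $L\geq2C\,\ell(W)$, and put
\[E_0=\ker(\Lambda-r_L)\cap P_L\cK,\qquad E_{m+1}=\operatorname{span}\pi(\mathcal F)E_m.\]
This is an increasing sequence of non-zero $U$-invariant subspaces of
$\ker(\Lambda-r_L)$. Under conjugation, $\mathcal F$ is a quotient of
$W\otimes\overline W$; so $E_m\subset P_{L+2m\ell(W)}\cK$ by \ref{rep}(i). By
\eqref{eq:few}, $\dim E_C\leq C$, and hence $E_m=E_{m+1}$ for some $m<C$.

The finite-dimensional space $E_m$ is then invariant under $\pi(C(G))$ and $U$. The
support of the restriction of $\pi$ to $E_m$ is a non-empty finite subset of
$\{g:|g|=r_L\}$, invariant under conjugation. As $G$ is connected, it consists of
central elements. But the centre of $G$ is finite, and $0<r_L\to0$. This is a
contradiction.
\end{proof}

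\begin{theorem}\label{thfibre}
Let $G=T\times S$, with $T$ a torus and $S$ simply connected, act ergodically on a
factor $M$. Then $M^T$ is a finite-dimensional factor, and there is a unique
representation $v$ of $S$ in $M^T$ such that $\alpha_s=\Ad v_s$ on $M$ for all
$s\in S$.
\end{theorem}
\begin{proof}
Suppose first that $T$ is trivial. For $\xi\in\mathfrak n$, let $h_\xi$ be the unique
element of $\cA$ with $\tau(h_\xi)=0$ which implements $\delta_\xi$. By uniqueness,
$h_\xi$ is skew-adjoint and $\alpha_g(h_\xi)=h_{\Ad(g)\xi}$. So $\mathfrak n$ is an
ideal and $\xi\mapsto h_\xi$ is a morphism of Lie algebras. Write $S=S_1\times S_2$,
where $S_1$ has Lie algebra $\mathfrak n$. Then $h$ integrates to a norm-continuous
representation of $S_1$ in $M$ which implements $\alpha|_{S_1}$. It has finitely many
isotypic components, so it generates a finite-dimensional invariant subalgebra $M_1$,
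which $S_2$ fixes pointwise. As $S$ is connected, it fixes the centre of $M_1$. So
$M_1$ is a factor and $M=M_1\otimes M_2$. The group $S_2$ acts ergodically on the
factor $M_2$, and no non-zero element of its Lie algebra acts on $M_2$ by an inner
derivation. By \ref{noinner}, $M_2$ is finite-dimensional, and so is $M$.

In the general case, we claim that $M^T$ is a factor. Let $\Gamma$ be the set of
characters $\chi$ of $T$ whose spectral subspace $M_\chi$ is non-zero. For
$\chi\in\Gamma$, a suitably normalized orthogonal basis $(x_k)$ of an irreducible
$G$-subspace of $M_\chi$ satisfies $\sum x_k^*x_k=\sum x_kx_k^*=1$, because both sums
are invariant and have the same trace. In particular, $\Gamma$ is a group. For
$c\in Z(M^T)$, let $\theta_\chi(c)=\sum x_kcx_k^*$. As $x_k^*M_\chi\subset M^T$, we
have
\[y\,c=\theta_\chi(c)\,y\quad\text{for all }y\in M_\chi,\]
and this relation characterizes $\theta_\chi(c)$. It follows that $\theta$ is a
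trace-preserving action of $\Gamma$ on $Z(M^T)$, which commutes with $G$. Its fixed
points are central in $M$, hence scalar.

The abelian group $\Gamma$ is diagonalizable on each $G$-isotypic component of
$Z(M^T)$. If $c$ and $c'$ are in the same eigenspace, $c^*c'$ is a scalar; so the
eigenspaces are lines, and they are $G$-invariant. As $S$ is perfect, it acts
trivially on them. Hence $Z(M^T)\subset M^G=\C$, which proves the claim.

By the first case, $M^T$ is a matrix algebra. The action of $S$ on it is implemented
by a unique representation $v$. We have $M=M^T\otimes M_3$, and $T$ acts ergodically
on $M_3$. The spectral subspaces of $T$ in $M_3$ have dimension at most one, so $S$
acts trivially on $M_3$. Thus $\alpha_s=\Ad v_s$.
\end{proof}

\section{The relative commutant}\label{relcom}

In this chapter, we return to a Yetter-Drinfel'd algebra with an ergodic coaction of
full spectrum, and we show that it contains a representation of the semisimple part of
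$G$ made of eigenvectors of the coaction (\ref{thYD}). We apply this to the relative
commutant (\ref{main}), and obtain Theorem A (\ref{cormain}).

\begin{theorem}\label{thYD}
Let $G=T\times S$, with $T$ a torus and $S$ simply connected. Let $(B,\beta,\hb)$ be a
braided-commutative Yetter-Drinfel'd algebra over $G$, with separable predual, such
that $\hb$ is ergodic and $\Sp(\hb)=G$. Then there is a representation $v$ of $S$ in
$B^T$ such that, for all $s\in S$:
\begin{enumerate}
\item $\beta_s=\Ad v_s$;
\item $\hb(v_s)=v_s\otimes\lambda_s$.
\end{enumerate}
\end{theorem}
\begin{proof}
(i) We use the decomposition \ref{centre}(ii). By \ref{thfibre}, each $B_x^T$ is a
matrix algebra, which contains a representation $v^x$ implementing $\beta^x|_S$. If
$(y_1,\dots,y_n)$ is an orthonormal basis of $B_x^T$ for the normalized trace, the
derivative of $v^x$ is $\xi\mapsto n^{-1}\sum_k\delta_\xi(y_k)y_k^*$. Such bases can
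be chosen measurably in $x$, so $x\mapsto v_s^x$ is measurable, and
$v_s=\int^\oplus v_s^x\,d\mu(x)$ satisfies (i).

(ii) We extend $v$ to $G$, trivially on $T$. Let $\cV\in B^T\otimes L^\infty(G)$ be
the unitary $g\mapsto v_g$. For $g\in G$ and $a\in B^T$, we have
\begin{equation}\label{eq:V}
\cV(1\otimes\lambda_g)\cV^*=v_g\otimes\lambda_g,\qquad
\cV(a\otimes1)\cV^*=\tilde a,\qquad
\cV(1\otimes\rho_g)\cV^*=\widetilde{v_g^*}\,(1\otimes\rho_g).
\end{equation}
Define $\Theta(b)=\cV^*\hb(b)\cV$. By braided-commutativity and \eqref{eq:V},
$\Theta(B)$ commutes with $B^T\otimes1$ and with $1\otimes\rho(G)$. So
\[\Theta(B)\subset((B^T)'\cap B)\otimes\cL(G).\]
As $T$ is central, the Yetter-Drinfel'd condition gives
$\hb(B^T)\subset B^T\otimes\cL(G)$, and therefore
$\Theta(B^T)\subset Z(B^T)\otimes\cL(G)$. Moreover, $Z(B^T)$ commutes with $v$, so it
is contained in $B^G=Z(B)$. Consequently, for $s\in S$,
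\[w_s=\Theta(v_s)^*(1\otimes\lambda_s)\quad\text{belongs to}\quad Z(B)\otimes\cL(G).\]
The Yetter-Drinfel'd condition, (i) and \eqref{eq:V} give
$\Theta(v_sbv_s^*)=\Ad(1\otimes\lambda_s)\Theta(b)$. So $w_s$ commutes with
$\Theta(B)$, and it follows that $w$ is a representation of $S$.

We claim that $w_s$ is central in $Z(B)\otimes\cL(G)$. For a coefficient $f=W_{kl}$,
the map $\Psi_f$ of \ref{coactions} is the restriction to $\cL(G)$ of the map
$Y\mapsto\sum_mW_{km}\,Y\,\overline{W_{lm}}$ of $B(L^2(G))$. So, for $f\in\cO(G)$, the
map $\id\otimes\Psi_f$ extends to a $B\otimes L^\infty(G)$-bimodule map of
$B\otimes B(L^2(G))$, and commutes with $\Ad\cV$. In particular,
\begin{equation}\label{eq:theta}
\Theta(\pi(f)b)=(\id\otimes\Psi_f)\Theta(b).
\end{equation}
Let $V$ be an irreducible representation of $G$, extended to $\cL(G)$. Write
$(\id\otimes V)(w_s)=\sum_lz_l\otimes Y_l$, with $z_l\in Z(B)$ and $Y_l\in B(V)$.
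Given a linear form $\omega$ on $B(V)$, put $f_l(g)=\omega([Y_l,V(g)])$. As $w_s$
commutes with $\Theta(b)$, we have
\[\sum_lz_l\,(\id\otimes f_l)\Theta(b)=0\quad\text{for all }b\in B.\]
Replacing $b$ by $\pi(f)b$, for all $f\in\cO(G)$, and using \eqref{eq:theta}, we get
$\sum_l(z_l\otimes1)(\id\otimes\Psi_{f_l})\Theta(b)=0$. Conjugating by $\cV$, we get
the same relation for $\hb(b)$, whence $\sum_lz_l\,\pi(f_l)b=0$. By \ref{indep},
$\sum_lf_l(g)z_l=0$ for all $g\in G$. So $(\id\otimes V)(w_s)$ commutes with
$1\otimes V(G)$, which proves the claim.

Thus $w$ is a representation of the perfect group $S$ in an abelian algebra, and
$w_s=1$. So $\Theta(v_s)=1\otimes\lambda_s$, which is (ii) by \eqref{eq:V}.
\end{proof}

\begin{lemma}\label{restrict}
Let $\alpha$ be an action of $G$ on a factor $N$, let $K=K(\alpha)$, and let
$q:H\to K^0$ be a finite covering, with $H$ connected. Then $K(\alpha\circ q)=H$.
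\end{lemma}
\begin{proof}
Let $B$ and $B_0$ be the relative commutants of $N$ in $N\rtimes G$ and
$N\rtimes K^0$. By \ref{coactions}, $B_0$ is the set of elements of $B$ with spectrum
in $K^0$. On $B_0$, the map $\pi(f)$ coincides with the map defined by $f|_{K^0}$.

Let $g\in K^0$, and suppose that $g\notin K(\alpha|_{K^0})$. As $K^0$ is open in $K$,
there is $f\in C^\infty(G)$ with $f(g)=1$, whose support meets $K$ only inside
$K^0\setminus K(\alpha|_{K^0})$. Then $\pi(f)B\subset B_0$ and $\pi(f)B_0=0$. So
$\pi(f^2)=0$, contradicting $g\in K$. Hence $K(\alpha|_{K^0})=K^0$.

The average $p$ of the $\lambda_z$, for $z\in\ker q$, is a central projection of
$N\rtimes H$, and $(N\rtimes H)p$ is isomorphic to $N\rtimes K^0$. This isomorphism
preserves the relative commutants of $N$, and carries $\pi(f\circ q)$ to $\pi(f)$. So,
if $f\in C^\infty(K^0)$ vanishes near $q(K(\alpha\circ q))$, it annihilates $B_0$.
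Therefore $q(K(\alpha\circ q))=K^0$. The closed subgroup $K(\alpha\circ q)$ then has
finite index in the connected group $H$, and is equal to $H$.
\end{proof}

\begin{theorem}\label{main}
Let $\alpha$ be an action of a compact Lie group $G$ on a factor $N$ with separable
predual. Let $B=N'\cap(N\rtimes G)$ and $K=K(\alpha)$. Then:
\begin{enumerate}
\item $K$ is a closed normal subgroup, which contains every $g$ such that $\alpha_g$
is inner, and $B\subset N\rtimes K$.
\item The restriction of $\alpha$ to the commutator subgroup $[K^0,K^0]$ is
implemented by a representation in $N$ of its universal covering.
\item If $K^0$ is semisimple, then $K=\{g\in G:\alpha_g\text{ is inner}\}$, and $B$ is
generated by the unitaries $u^*\lambda_k$, where $k\in K$ and $u$ is a unitary of $N$
such that $\alpha_k=\Ad u$.
\end{enumerate}
\end{theorem}
\begin{proof}
(i) If $\alpha_g=\Ad u$, then $u^*\lambda_g$ belongs to $B$ and has spectrum $\{g\}$.
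The other assertions follow from \ref{subgroup} and \ref{coactions}.

(ii) Choose a finite covering $q:T\times S\to K^0$ as in \ref{groups}. By
\ref{restrict} and \ref{YD}, we can apply \ref{thYD} to the relative commutant of $N$
in $N\rtimes(T\times S)$. By \ref{thYD}(ii), the unitary $u_s=v_s^*\lambda_s$ is fixed
by the dual coaction, so it belongs to $N$. As $v$ commutes with $N$, the unitary
$u_s$ implements $\alpha_{q(s)}$, and
$u_su_t=v_t^*u_s\lambda_t=u_{st}$.

(iii) Here $T$ is trivial. The representation $s\mapsto u_s^*\lambda_{q(s)}$ of $S$
generates a subalgebra $D$ of $B$ which is a direct sum of matrix algebras, and
$N\rtimes K^0=N\vee D\cong N\otimes D$. As $K/K^0$ is finite, every element of $B$ is
a finite sum of elements with spectrum in a single coset $K^0k$, and every coset
carries a non-zero such element $b$. Then $y=b\lambda_k^*$ belongs to $N\otimes D$,
and $ay=y\,\alpha_k(a)$ for all $a\in N$. The slices of $y$ by normal forms on $D$ are
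elements of $N$ which satisfy the same relation, and one of them is non-zero. As $N$
is a factor, $\alpha_k=\Ad u$ for some unitary $u$, and all these slices are multiples
of $u^*$. So $b\in D\,u^*\lambda_k$, which gives the result.
\end{proof}

\begin{corollary}\label{cormain}
Theorem A holds.
\end{corollary}
\begin{proof}
If $G^0$ is semisimple, so is its connected closed normal subgroup $K^0$. Then
Theorem A(i) follows from \ref{main}(iii) and \ref{cross}.

Let now $G$ be arbitrary, and let $T$ be the identity component of the centre of
$G^0$. A strictly outer action is outer, and its restriction to $T$ is strictly outer.
Conversely, suppose that $\alpha$ is outer and that $N'\cap(N\rtimes T)=\C$. By
\ref{main}(ii), $K^0$ is a torus. It is normal in $G^0$, hence contained in $T$. So
$N'\cap(N\rtimes K^0)=\C$, and $K^0$ is trivial by \ref{restrict}. By
\ref{main}(iii), $B=\C$.
\end{proof}

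\section{Classification of the actions on the hyperfinite $\mathrm{II}_1$ factor}\label{class}

In this chapter, $G$ is simply connected, and $\alpha$ is an action of $G$ on a factor
$N$ isomorphic to $R$, with trace $\tau$. By \ref{main}, the group $K$ of elements
acting by inner automorphisms is closed and normal. We define the invariant of
$\alpha$ (\ref{u}), describe the fixed points of the stabilized action (\ref{stable}),
and prove Theorem B (\ref{classification}).

\begin{lemma}\label{u}
There is a representation $u$ of $K$ in $N$ such that $\alpha_k=\Ad u_k$ and
$\alpha_g(u_k)=u_{gkg^{-1}}$ for all $k\in K$ and $g\in G$. It is unique up to
multiplication by a one-dimensional representation of $K$.
\end{lemma}
\begin{proof}
We can write $G=K^0\times G_1$ and $K=K^0\times F$, where $F$ is a finite central
subgroup of $G_1$. On $K^0$, the representation $u$ is given by \ref{main}(ii). It is
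unique because $K^0$ is perfect, and its uniqueness gives the covariance relation.

For $z\in F$, choose a unitary $u_z$ implementing $\alpha_z$. Then
$\alpha_g(u_z)=\chi(g)u_z$ for a character $\chi$ of $G$, which is trivial. So $u_z$
is invariant, and commutes with every unitary implementing an element of $K$. The
$u_z$ and the scalars thus generate an abelian extension of $F$ by the circle, and
such an extension splits. The last assertion holds because $N$ is a factor.
\end{proof}

For $\sigma\in\Irr(K)$, let $m_\alpha(\sigma)$ be the trace of the $\sigma$-isotypic
projection of $u$. Then $m_\alpha$ is a probability measure on $\Irr(K)$. By \ref{u},
the pair $(K,[m_\alpha])$ depends only on the conjugacy class of $\alpha$.

Let $\cH$ be a countably infinite multiple of $L^2(G)$, and let us denote again by
$\lambda$ the representation of $G$ on $\cH$. We equip $\cN=N\otimes B(\cH)$ with the
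action $\alpha\otimes\Ad\lambda$ and with the trace $\tr=\tau\otimes\Tr$. Let
$\zeta_\sigma$ be the $\sigma$-isotypic projection of the representation
$k\mapsto u_k\otimes\lambda_k$ of $K$. It is non-zero for every $\sigma$.

\begin{lemma}\label{stable}
The $\zeta_\sigma$ are the minimal central projections of $\cN^G$. Each
$\cN^G\zeta_\sigma$ is a factor of type $\mathrm{II}_\infty$, on which $\tr$ is
semi-finite.
\end{lemma}
\begin{proof}
By \ref{cross}, $\cN^G$ is an infinite amplification of $N\rtimes G$, whose centre is
$B^G$. By \ref{main}(iii), $B$ is generated by the representation
$b_k=u_k^*\lambda_k$ of $K$. We have $\beta_g(b_k)=b_{gkg^{-1}}$, and $G$ acts on $K$
by inner automorphisms. So $B^G$ is generated by the elements
$\int_K\chi_\sigma(k)b_k\,dk$. In the picture of \ref{cross},
\[(b_k\xi)(h)=u_{k'}^*\,\xi(k'h),\qquad\text{where }k'=hkh^{-1}.\]
Hence $\int_K\chi_\sigma(k)b_k\,dk=\int_K\chi_\sigma(k)(u_k\otimes\lambda_k)^*\,dk
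=\zeta_\sigma/\dim\sigma$. This proves the first assertion.

The trace is semi-finite on $\cN^G$, because $\cH$ is a sum of finite-dimensional
representations. If $p$ were a minimal projection of $\cN^G$, it would have finite
trace, and $G$ would act ergodically on the $\mathrm{II}_1$ factor $p\cN p$. This is
excluded by \ref{thfibre}.
\end{proof}

\begin{theorem}\label{classification}
The map $\alpha\mapsto(K,[m_\alpha])$ is a bijection from the set of conjugacy classes
of actions of $G$ on $R$ onto the set of pairs $(K,[m])$ described in Theorem B.
\end{theorem}
\begin{proof}
Let $K$ be a closed normal subgroup and $m$ a probability measure on $\Irr(K)$. Let
$\gamma$ be the minimal action of $G/K$ on $R$ (\ref{known}); it is the trivial action
if $K=G$. We view $\gamma$ as an action of $G$, with $u=1$, and we apply \ref{stable}
to $\cR=R\otimes B(\cH)$. We get a projection $p_m\in\cR^G$ such that
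$\tr(p_m\zeta_\sigma)=m(\sigma)$ for all $\sigma$. The factor $p_m\cR p_m$ is
isomorphic to $R$. By \ref{cross}, the elements of $G$ which act on it by inner
automorphisms are those of $K$, and they are implemented by $(1\otimes\lambda_k)p_m$.
So this action has invariant $(K,[m])$.

Let now $\alpha$ be any action on $N\cong R$ with invariant $(K,[m])$, and choose $u$
so that $m_\alpha=m$. By \ref{stable}, there is a projection $q\in\cN^G$ with
$\tr(q)=1$ and $(u_k\otimes\lambda_k)q=q$ for all $k\in K$. The factor $q\cN q$ is
isomorphic to $R$, the group $K$ acts trivially on it, and the action of $G/K$ is
outer by \ref{cross}. By Theorem A, this action is minimal, and so, by \ref{known}, it
is conjugate to $\gamma$.

Consider $\cN_2=\cN\otimes B(\cH)$, with the diagonal action. As $\cH\otimes\cH$ is
isomorphic to $\cH$ as a representation, \ref{stable} applies to $\cN_2$. The minimal
central projections $\zeta'_\sigma$ of $\cN_2^G$ are the isotypic projections of the
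representation $u\otimes\lambda\otimes\lambda$ of $K$.

The corner of $\cN_2$ defined by $q\otimes1$ is $q\cN q\otimes B(\cH)\cong\cR$. This
identification preserves the actions, the traces and the representations of $K$. So we
may view $p_m$ as a projection of $\cN_2^G$, with $\tr(p_m\zeta'_\sigma)=m(\sigma)$.
On the other hand, let $p_0$ be the rank one projection on an invariant vector of
$\cH$, and $p=1\otimes p_0\otimes p_0$. Then $p\cN_2p$ is equivariantly isomorphic to
$N$, and $\tr(p\zeta'_\sigma)=m(\sigma)$. So $p$ and $p_m$ are equivalent in
$\cN_2^G$, and $\alpha$ is conjugate to the action on $p_m\cR p_m$.
\end{proof}

\section{Examples}\label{ex}

In this chapter, we make the results explicit for simple groups (\ref{simple},
\ref{su2}), and we recall why the torus must appear in Theorem A (\ref{circle}).

\subsection{Centre-free simple groups}\label{simple}
Let $G$ be connected, simple and centre-free, and let $\alpha$ be an action of $G$ on
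a factor $N$ with separable predual, of any type. By \ref{main}, there are only two
possibilities. Either $\alpha$ is implemented by a representation in $N$ of the
universal covering of $G$, or $\alpha$ is minimal. So, as soon as one automorphism
$\alpha_g$ is not inner, $N^G$ is an irreducible subfactor of $N$, and the
intermediate subfactors correspond to the closed subgroups of $G$ (\cite{ILP}). On
$R$, all actions of $G$ which are not inner are conjugate.

\subsection{The group $\mathrm{SU}(2)$}\label{su2}
By \ref{classification}, the actions of $\mathrm{SU}(2)$ on $R$ form three families.
\begin{enumerate}
\item If $K=\{1\}$, there is one action, the minimal one.
\item If $K=\{\pm1\}$, there is one action for each $t\in[0,1/2]$. The element $-1$
acts by $\Ad(1-2p)$, where $p$ is an invariant projection of trace $t$. For $t=0$, we
get the minimal action of $\mathrm{SO}(3)$.
\item If $K=\mathrm{SU}(2)$, the action is inner, and is determined by a probability
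measure on the set of spins.
\end{enumerate}

\subsection{The circle}\label{circle}
This example is classical. Consider a weakly mixing measure-preserving transformation
of a non-atomic standard probability space $X$, and the dual action $\alpha$ of the
circle on $L^\infty(X)\rtimes\mathbb Z\cong R$. The fixed point algebra is
$L^\infty(X)$, so $\alpha$ is not minimal. If $\alpha_z=\Ad u$, then $u$ commutes with
the maximal abelian subalgebra $L^\infty(X)$, so it belongs to it, and it is an
eigenfunction of the transformation, with eigenvalue $z$ or $\bar z$. By weak mixing,
$z=1$. So $\alpha$ is outer, and the condition on the central torus cannot be removed
from Theorem A(ii).

\end{document}
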